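\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\freq}{\mathcal S}
\newcommand{\kk}{\varkappa}
\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{oss}[lemma]{Remark}

\title[A finiteness theorem for the thin obstacle problem]{A finiteness theorem for the thin obstacle problem in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the thin obstacle problem in $\R^3$ with an analytic superharmonic obstacle, we prove that the coincidence set has finitely many components and that the free boundary is a finite union of points and analytic arcs. This is a three-dimensional counterpart of the planar theorems of Lewy and Sakai.

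The result follows from a complete classification, for any analytic obstacle, of the free boundary points of frequency two. Each of them is an isolated point, a point of an analytic arc, a cusp or a double point. We compute the width of cusps and double points, which are never subanalytic, and we show that every type in the list occurs. As a second application, we prove that a convex analytic punch pressed into an elastic half-space produces a singular free boundary only at isolated depths.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the shape of the coincidence set in the three-dimensional \emph{thin obstacle problem}. Given an obstacle $\varphi$ on the plane $\{x_3=0\}$, we consider local minimizers of $\int|\nabla u|^2\,dx$ among the functions that are even in $x_3$ and satisfy $u\ge\varphi$ on the plane. The \emph{coincidence set} $\Lambda(u)$ is the part of the plane where $u=\varphi$. The \emph{free boundary} $\Gamma(u)$ is its boundary in the plane.

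An analytic obstacle has an even harmonic extension near each point, and subtracting it reduces local questions to the case $\varphi=0$. When no obstacle is mentioned, \emph{solution} means minimizer with $\varphi=0$. We write $\freq^\lambda(u)$ for the set of points $x_0\in\Gamma(u)$ at which Almgren's frequency
$$
\lim_{r\to0}\frac{r\int_{B_r(x_0)}|\nabla u|^2}{\int_{\de B_r(x_0)}u^2}
$$
equals $\lambda$. The points of frequency $3/2$ are called \emph{regular}, and those of even frequency \emph{singular}.

\subsection{State of the art}
In dimension two, Lewy \cite{Le} proved that the coincidence set of an analytic thin obstacle consists of finitely many points and intervals. For the classical obstacle problem in the plane, Sakai \cite{Sa1,Sa2}, following Caffarelli and Rivi\`ere \cite{CR}, showed that the only singularities are isolated points, analytic arcs, cusps and double points. These results, like the recent finiteness theorem of Ferreri, Spolaor and Velichkov \cite{FSV}, rely on the complex structure of the plane. Such statements fail for data that are only smooth \cite{Sch,FR}.

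In higher dimension, the regular free boundary is $C^{1,\alpha}$ by Athanasopoulos, Caffarelli and Salsa \cite{ACS}, and analytic by Koch, Petrosyan and Shi \cite{KPS}. Garofalo and Petrosyan \cite{GP} covered the singular set by $C^1$ manifolds. Colombo, Spolaor and Velichkov \cite{CSV} improved this to $C^{1,\log}$ by means of a logarithmic epiperimetric inequality. Finer expansions outside lower-dimensional sets are due to Fern\'andez-Real and Jhaveri \cite{FJ}, to Franceschini and Serra \cite{FSe} and, for the classical problem, to Franceschini and Zato\'n \cite{FZ}. The whole free boundary is rectifiable and has locally finite measure, by Focardi and Spadaro \cite{FoS}.

Many frequencies occur in general, including some that are absent in the plane \cite{FSa}. However, Barrios, Figalli and Ros-Oton \cite{BFR} proved that only $3/2$ and $2$ occur for superharmonic obstacles. This case includes the contact of a convex rigid punch with an elastic half-space.

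None of these results prevents infinitely many components of $\Lambda(u)$ from accumulating at a singular point. To our knowledge, this was open in dimension three even for superharmonic obstacles.

\subsection{Main results}
We write points of $\R^3$ as $(y,t,x_3)$.

\subsubsection{Classification of the points of frequency two}

\begin{theo}[Classification]\label{t:class}
Let $u$ be a solution in $B_1\subset\R^3$ and let $0\in\freq^2(u)$. After a rotation of the plane, exactly one of the following holds in a small square $Q=(-r,r)^2$.
\begin{enumerate}[(i)]
\item \emph{Isolated point:} $\Lambda(u)\cap Q=\{0\}$.
\item \emph{Arc:} $\Lambda(u)\cap Q$ is the graph of an analytic function of $y$, and $u$ is harmonic near $Q$.
\item \emph{Cusp:} $\Lambda(u)\cap Q=\{0\le y<r,\ g_-(y)\le t\le g_+(y)\}$.
\item \emph{Double point:} $\Lambda(u)\cap Q=\{|y|<r,\ g_-(y)\le t\le g_+(y)\}$.
\end{enumerate}
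In {\rm(iii)} and {\rm(iv)} the functions $g_\pm$ are $C^1$, with $g_\pm(0)=g_\pm'(0)=0$. For $y\ne0$ they are analytic, $g_-<g_+$, and their graphs consist of regular points. Moreover, there is an integer $l\ge2$, odd in {\rm(iii)} and even in {\rm(iv)}, such that, as $y\to0$,
\begin{equation}\label{e:width}
\big(g_+(y)-g_-(y)\big)^2=
\begin{cases}
|y|^l\,\big|\log|y|\big|^{-1-\frac{\nu}{l-2}+o(1)}&\text{if }l\ge3,\\[2pt]
y^2\exp\Big(-(2+o(1))\sqrt{|\log|y||}\Big)&\text{if }l=2.
\end{cases}
\end{equation}
Here $\nu=1$ in {\rm(iii)} and $\nu=2$ in {\rm(iv)}.
\end{theo}

We call $l$ the \emph{order} of the point. The list is the same as Sakai's, but the width \eqref{e:width} is never comparable to a power of $|y|$. Hence $\Lambda(u)$ is not subanalytic at any cusp or double point. Cases (i) and (ii) are realized by harmonic polynomials, and the other cases occur as well.

\begin{theo}[Existence]\label{t:exist}
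For every integer $l\ge2$ there is a solution with a cusp (if $l$ is odd) or a double point (if $l$ is even) of order $l$.
\end{theo}

\subsubsection{Application I: finiteness of the coincidence set}
Let $\varphi$ be of class $C^4$, with $\{\varphi>0\}$ nonempty and bounded. We consider the two settings of \cite{BFR}:
\begin{enumerate}
\item[(A)] $u$ solves the problem in $\R^3$ and vanishes at infinity, and $\Delta\varphi\le0$ in $\{\varphi>0\}$;
\item[(B)] $u$ solves the problem in $B_1$ and vanishes on $\de B_1$, the set $\{\varphi>0\}$ is compactly contained in the unit disc, and $\Delta\varphi\le-c<0$ there.
\end{enumerate}

\begin{theo}[Finiteness]\label{t:finite}
Assume {\rm(A)} or {\rm(B)}, and let $\varphi$ be analytic in $\{\varphi>0\}$. Then $\Gamma(u)$ is the disjoint union of a finite set $F$, finitely many analytic Jordan curves, and finitely many analytic arcs with endpoints in $F$. Each point of $F$ is an isolated point, a cusp or a double point. In particular, $\Lambda(u)$ and its complement in the plane have finitely many connected components.
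\end{theo}

\subsubsection{Application II: singular depths of indentation}
Along monotone families, the free boundary is known to be regular for almost every value of the parameter \cite{FR,FT}. In the present setting the exceptional values are isolated.

\begin{theo}[Singular depths]\label{t:loads}
Let $\varphi$ be analytic in $\R^2$, with $\Delta\varphi\le0$ and $\varphi\to-\infty$ at infinity. For $\tau>-\max\varphi$, let $u_\tau$ be the solution of {\rm(A)} with obstacle $\varphi+\tau$. Then every compact interval of $(-\max\varphi,\infty)$ contains only finitely many $\tau$ for which $u_\tau$ has a singular point.
\end{theo}

\begin{oss}
We do not obtain local finiteness at points of frequency greater than two, which can occur when the obstacle is not superharmonic. Nor do we obtain it in dimension four or more.
\end{oss}

\subsubsection{Idea of the proof}
Near a point with blow-up $t^2-x_3^2$, we subtract from $u$ the potential of the measure $-\Delta u$ in a thin strip. What remains is analytic in the strip. Its minimum in $t$ is a holomorphic function $h(y)$, and contact occurs roughly where $h<0$.

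The main difficulty is to exclude that $h$ vanishes to infinite order while changing sign infinitely often. As in Pringsheim's theorem on power series, all parts of a positive measure contribute with the same sign to the even Taylor coefficients of its potential. This gives a three-interval inequality, and a selection of scales in the style of Borel's growth lemma turns it into unique continuation.

At points of finite order we use a three-scale argument of the type introduced by Simon \cite{Si}, followed by a blow-up at the scale of the width. The logarithms come from the capacity of a thin wire, a law familiar in the asymptotic theory of line contact \cite{Ka}.

\subsection{Organization of the paper}
Section \ref{s:prelim} contains known facts and the construction of $h$. Section \ref{s:uc} proves unique continuation, and Section \ref{s:order} defines the order of a point. Theorems \ref{t:class} and \ref{t:exist} are proved in Sections \ref{s:class} and \ref{s:exist}. The two applications are in Section \ref{s:global}.

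\section{Preliminaries}\label{s:prelim}

Let $u$ be a solution, $v$ its trace on the plane, and $G(x)=|x|^{-1}$. The \emph{pressure} $\mu=-\Delta u/4\pi$ is a nonnegative measure on $\Lambda(u)$, with density $-\de_3u(\cdot,0^+)/2\pi$. The variable of integration for $\mu$ is written $z=(z_1,z_2)$. We set $P=t^2-x_3^2$.

\subsection{Known properties of solutions}
We use the following facts, most of which are collected in \cite{PSU}.
\begin{enumerate}
\item[(P1)] $\|u\|_{C^{1,1/2}(B_{1/2}^+)}\le C\|u\|_{L^1(B_1)}$ \cite{AC}. The modulus of the difference of two solutions is subharmonic, and so is the modulus of a tangential derivative of a solution.
\item[(P2)] The frequency is upper semicontinuous under convergence of points and solutions. At a free boundary point it is either $3/2$ or at least $2$. Near a regular point, $\Gamma(u)$ is an analytic arc of regular points \cite{ACS,KPS}.
\item[(P3)] Let $\mathcal K_2$ be the set of nonzero homogeneous harmonic quadratic polynomials that are even in $x_3$ and nonnegative on the plane. If $x_0\in\freq^2(u)$, then $r^{-2}u(x_0+r\,\cdot)$ converges as $r\to0$ to an element of $\mathcal K_2$, the \emph{blow-up}. For every $p\in\mathcal K_2$, the function $r\mapsto r^{-6}\int_{\de B_r}(u(x_0+\cdot)-p)^2$ is nondecreasing \cite{GP}.
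\item[(P4)] There is $c_0>0$ with the following property \cite{ACS}. Let $f\in C(B_1)$ vanish on a closed subset of the plane and be harmonic outside it. If $f\ge-c_0$ in $B_1$ and $f\ge1$ where $|x_3|\ge c_0$, then $f\ge0$ in $B_{1/2}$.
\end{enumerate}
If the blow-up at a point of $\freq^2(u)$ is positive on the punctured plane, then the point is isolated in $\Lambda(u)$. Otherwise, after a rotation and a multiplication by a constant, the blow-up is $P$.

\subsection{Removing the pressure from a strip}
A solution $u$ in $B_{100}$ is \emph{$\delta$-close} if $|u-P|\le\delta$ there. For such a solution, $\mu$ will denote the pressure restricted to $B_{50}$. It has bounded density and mass at most $C\delta$, and $\Lambda(u)\subset\{|t|\le\sqrt\delta\}$. The function $W=u-G*\mu$ is harmonic in $B_{50}$. Hence it extends holomorphically to the ball of radius $10$ in $\C^3$, where $|W-P|\le C\delta$.

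For $|y_0|\le1$ and $0<s\le1$, consider the strip and the complex disc
$$
S=S(y_0,s)=\{z\in\R^2:|z_1-y_0|<s\},\qquad D=D(y_0,s)=\{y\in\C:|y-y_0|<s/2\}.
$$
We set
$$
M(y_0,s)=\mu(S),\qquad \kk(y_0,s)=\delta+\int_{\R^2\setminus S}\frac{d\mu(z)}{|z_1-y_0|^3},
$$
$$
W_S=u-G*(\mu|_S)=W+G*(\mu|_{\R^2\setminus S}),
$$
and we denote by $w_S$ the trace of $W_S$. The strip is \emph{admissible} if $\kk\le\delta_0$.

An absolute constant $\eta\in(0,1/2)$ will be fixed in Section \ref{s:uc}. The constants $C,c$ may depend on it, and $\delta_0$ is small in terms of it. When the center is understood, we write $M(s)$, $w_s$, $D_s$ and so on.

\begin{lemma}\label{l:strip}
Let $S=S(y_0,s)$ be admissible.
\begin{enumerate}[(a)]
\item The function $w_S$ extends holomorphically to
$$\Omega=\{|y-y_0|<(1-\eta)s,\ |{\rm Re}\,t|<2,\ |{\rm Im}\,t|<\eta s/2\},$$
and $|\de^\alpha(w_S-t^2)|\le C\kk$ in $\Omega$ for $|\alpha|\le2$. Also, $|D^2(W_S-P)|\le C\kk$ at the points of $B_5$ with $|y-y_0|<s/2$.
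\item On the disc $|y-y_0|<(1-\eta)s$ there is a holomorphic function $g_S$, real on the real axis, with $\de_tw_S(y,g_S(y))=0$ and $|g_S|+|g_S'|\le C\kk$. The function $h_S(y):=w_S(y,g_S(y))$ satisfies, for real $y$ and $|t|\le1$,
\begin{equation}\label{e:normal}
\tfrac12(t-g_S(y))^2\le w_S(y,t)-h_S(y)\le2(t-g_S(y))^2 .
\end{equation}
\item If $S'=S(y_0',s')\subset S$ is admissible, then on the common domain
\begin{equation}\label{e:pert}
|h_{S'}-h_S|+s'|g_{S'}-g_S|\le C\mu(S)/s'.
\end{equation}
If $y_0'=y_0$, then
\begin{equation}\label{e:flow}
h_{s'}(y)-h_s(y)=\int_{s'\le|z_1-y_0|<s}G\big((y,g_{|z_1-y_0|}(y))-z\big)\,d\mu(z).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_0=0$, $(y,t)\in\Omega$ and $|z_1|\ge s$. Put $R=|(z_1,z_2-{\rm Re}\,t)|\ge|z_1|$. The two factors $y-z_1\pm i(t-z_2)$ of $(y-z_1)^2+(t-z_2)^2$ have modulus at least $R-|y|-|{\rm Im}\,t|\ge\eta R/2$. Therefore $G(\cdot-z)$ extends to $\Omega$, with
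\begin{equation}\label{e:kernel}
|\de^\alpha G((y,t)-z)|\le C|z_1|^{-1-|\alpha|}\qquad(|\alpha|\le2).
\end{equation}
This gives (a), the bound at real points of $B_5$ being immediate.

The map $t\mapsto t-\frac12\de_tw_S(y,t)$ is bounded by $C\kk$, is $C\kk$-Lipschitz in $(y,t)$, and is real at real points. So it is a contraction of $\{|{\rm Re}\,t|\le1,\ |{\rm Im}\,t|\le\eta s/4\}$ into itself. Its fixed point is $g_S(y)$, and (b) follows.

For (c), join $S'$ to $S$ by an increasing family of strips. The corresponding functions $w$ satisfy the bounds in (a) on the domain attached to $S'$. They depend on the strip in a Lipschitz way, since $\mu$ has bounded density. Because $\de_tw=0$ on the graph of $g$, the derivative of $h$ along the family equals that of $w$, evaluated on the graph. This gives \eqref{e:flow}. Differentiating also the equation for $g$ and using \eqref{e:kernel}, we get \eqref{e:pert}.
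\end{proof}

At a point $z\in\Lambda(u)$ with $z_1\in D$ we have $w_S+G*(\mu|_S)=0$. Hence, by \eqref{e:normal},
\begin{equation}\label{e:contact}
\tfrac12(z_2-g_S(z_1))^2+G*(\mu|_S)(z)\le-h_S(z_1).
\end{equation}
We define the \emph{excess} of an admissible strip, and its scale invariant version, by
$$
\EE(y_0,s)=\frac{M(y_0,s)}s+\sup_{D(y_0,s)}|h_s|,\qquad e(y_0,s)=\frac{\EE(y_0,s)}{s^2}.
$$
By \eqref{e:pert}, for $s'\le s$,
\begin{equation}\label{e:mono}
\EE(y_0,s')\le C\frac s{s'}\,\EE(y_0,s).
\end{equation}

\subsection{Strips centered at singular points}

\begin{lemma}\label{l:sing}
Let $u$ be $\delta$-close, with $\delta$ small, and let $x_0=(y_0,t_0)\in\freq^2(u)\cap B_{1/2}$. Then $\Lambda(u)\cap B_{50}\subset\{|t-t_0|\le|y-y_0|\}$, and for all $s\in(0,1]$,
$$
\kk(y_0,s)+e(y_0,s)+s^{-1}\sup_{D_s}|g_s-t_0|\le C\sqrt\delta .
$$
\end{lemma}

\begin{proof}
Since $|t_0|\le\sqrt\delta$, (P3) and (P1) give $|u(x_0+x)-P(x)|\le C\sqrt\delta\,|x|^2$ for $|x|\le60$. This proves the first claim.

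Let $Y=y^2+t^2-2x_3^2$. By Green's identity,
$$
\frac d{dr}\Big(r^{-6}\int_{\de B_r}u(x_0+\cdot)\,Y\Big)=r^{-6}\int_{B_r(x_0)}|z-x_0|^2\,\Delta u .
$$
The quantity in brackets has oscillation at most $C\sqrt\delta$ on $(0,60)$. Integrating, we find $\int|z-x_0|^{-3}d\mu\le C\sqrt\delta$. Thus $\kk\le C\sqrt\delta$ and $M(s)\le C\sqrt\delta s^3$.

The function $W_s-P(\cdot-x_0)$ is harmonic in $B_s(x_0)$, and the mean of its modulus there is at most $C\sqrt\delta s^2$. So its value and gradient at $x_0$ are at most $C\sqrt\delta s^2$ and $C\sqrt\delta s$. Together with the bound on second derivatives in Lemma \ref{l:strip}(a), this gives the estimates for $g_s$ and $h_s$.
\end{proof}

Suppose that $0\in\freq^2(u)$ has blow-up $P$. The rescalings $r^{-2}u(r\,\cdot)$ are $\delta(r)$-close, with $\delta(r)\to0$. Since $\Lambda(u)$ lies in the cone of Lemma \ref{l:sing}, the functions $g,h,\EE$ commute with rescaling. In particular,
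\begin{equation}\label{e:origin}
e(0,s)\to0\quad\text{and}\quad\sup_{D_s}|g_s'|\to0\qquad\text{as }s\to0 .
\end{equation}

\subsection{The capacity of a thin wire}

\begin{lemma}\label{l:cap}
Let $S(y_0,s)$ be admissible, with excess $\EE>0$, and let $J\subset D_s$ be a real interval with $|J|^2\ge\EE$. Then
$$
\mu(J\times\R)\Big(\log\frac{|J|^2}{\EE}-C\Big)\le(1+C\kk)\,|J|\,\sup_J(h_s)_- .
$$
In particular, if $e(y_0,s)\le c$, then
\begin{equation}\label{e:cap}
M(y_0,s/2)\le\frac{C\,s\,\EE(y_0,s)}{|\log e(y_0,s)|}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\pi$ be the projection of $\mu|_{J\times\R}$ onto $J$, and let $\eps=3\sqrt\EE$. By \eqref{e:contact}, two coincidence points over $J$ satisfy $|z-z'|\le(1+C\kk)(|z_1-z_1'|+\eps)$. By \eqref{e:contact} again,
$$
\iint\frac{d\pi(y)\,d\pi(y')}{|y-y'|+\eps}\le(1+C\kk)\,\pi(J)\sup_J(h_s)_- .
$$
For $x\ge0$ we have $(x+\eps)^{-1}=2\int_0^\infty(\rho-x)_+(\rho+\eps)^{-3}d\rho$. By the Cauchy--Schwarz inequality,
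$$
\iint(\rho-|y-y'|)_+\,d\pi\,d\pi=\int_\R\pi([a,a+\rho])^2\,da\ge\frac{\rho^2\pi(J)^2}{|J|+\rho}.
$$
So the first double integral is at least $\pi(J)^2|J|^{-1}(2\log(|J|/\eps)-C)$. If $\EE=0$, then $M=0$ and \eqref{e:cap} is trivial.
\end{proof}

\section{Unique continuation at points of infinite order}\label{s:uc}

\begin{prop}\label{p:uc}
Let $0\in\freq^2(u)$ have blow-up $P$, and suppose that $\EE(0,s)=O(s^N)$ for every $N$. Then $\EE(0,s)=0$ for small $s$, and case {\rm(ii)} of Theorem \ref{t:class} holds.
\end{prop}

After rescaling we may assume that $u$ is $\delta$-close, with $\delta$ as small as we wish. We use a real version of the excess, which is monotone with respect to inclusion of intervals:
$$
E(y_0,r)=M(y_0,r)+\sup_{|y-y_0|<r}m(y),\qquad\text{where}\quad m(y)=\min_{|t|\le1}v(y,t)\ge0 .
$$
Since $\mu$ has bounded density, $0\le G*(\mu|_S)\le C\mu(S)^{1/2}$. So, for an admissible strip and real $y\in D_s$,
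\begin{equation}\label{e:hm}
h_s(y)\le m(y)\le h_s(y)+CM(s)^{1/2}.
\end{equation}
By \eqref{e:contact}, it follows that
\begin{equation}\label{e:near}
|z_2-g_s(z_1)|\le CM(s)^{1/4}\qquad\text{if }z\in\Lambda(u),\ z_1\in D_s .
\end{equation}
Moreover $|h_s|\le1$ in $D_s$, and $|h_s|\le CE(y_0,s)^{1/2}$ on its real diameter. The two-constants theorem gives $\sigma\in(0,1/2)$, \emph{independent of $\eta$}, such that
\begin{equation}\label{e:two}
|h_s(y)|\le CE(y_0,s)^\sigma\qquad\text{for complex }|y-y_0|\le s/4 .
\end{equation}
We denote by $[f]_k$ the coefficient of $(y-y_0)^k$ in the Taylor series of $f$.

\subsection{Positivity of the Taylor coefficients}

\begin{lemma}\label{l:pos}
Let $S(y_0,s)$ be admissible, with $s\le1/8$, and let $j\ge1$ be an integer such that
\begin{equation}\label{e:thr}
M(y_0,8s)\le c\,s^{12}(1-\eta)^{8j},
\end{equation}
where $c$ is small. Then for every $z\in{\rm spt}\,\mu$ with $|z_1-y_0|=s$,
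$$
\big[G\big((\,\cdot\,,g_s(\cdot))-z\big)\big]_{2j}\ge\tfrac14s^{-2j-1}.
$$
\end{lemma}

\begin{proof}
Let $y_0=0$ and $\gamma=g_{8s}$. We compare the given kernel with
$$
K(y)=G\big((y,\gamma(y))-(z_1,\gamma(z_1))\big)=\frac{\omega(y)}{s\,(1-y/z_1)},
$$
where
$$
\omega(y)=\Big(1+\Big(\frac{\gamma(y)-\gamma(z_1)}{y-z_1}\Big)^2\Big)^{-1/2}.
$$
The function $\omega$ is holomorphic for $|y|<4s$, where $|\omega-1|\le C\delta_0$. Hence
$$
[K]_{2j}=s^{-2j-1}\sum_{k\le2j}[\omega]_k\,z_1^k\ge\tfrac12s^{-2j-1}.
$$
By \eqref{e:pert}, $|g_s-\gamma|\le Cs^{-2}M(8s)$ for $|y|<(1-\eta)s$. By \eqref{e:near}, $|z_2-\gamma(z_1)|\le CM(8s)^{1/4}$. So, by \eqref{e:kernel}, the two kernels differ by at most $Cs^{-4}M(8s)^{1/4}$ on the disc $|y|<(1-\eta)s$. By Cauchy's estimate and \eqref{e:thr}, their coefficients of order $2j$ differ by at most $\frac14s^{-2j-1}$.
\end{proof}

\subsection{A three-interval inequality}

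\begin{lemma}\label{l:three}
Let $S(y_0,r)$ be admissible, and let $R=2^ar\le1/8$ for an integer $a\ge5$. Let $j\ge2$. Assume \eqref{e:thr} for all $s\in[r,R]$, and assume $E(y_0,r)^\sigma\le(r/R)^{2j}$. Then
$$
E(y_0,R/32)\le CR^{-1}2^{-j}.
$$
\end{lemma}

\begin{proof}
Let $y_0=0$. By \eqref{e:two}, $|[h_r]_{2j}|\le C(4/R)^{2j}$. Also $|[h_R]_{2j}|\le(2/R)^{2j}$. Formula \eqref{e:flow} and Lemma \ref{l:pos} then give
$$
\int_{r\le|z_1|<R}|z_1|^{-2j-1}d\mu\le C(4/R)^{2j}.
$$
Since $M(r)\le(r/R)^{2j}$, we obtain
\begin{equation}\label{e:mass}
M(s)\le C(4s/R)^{2j}\qquad\text{for }r\le s\le R .
\end{equation}

Put $\bar R=R/8$. Near $y=0$ we write
$$h_{\bar R}=h_r+\sum_s(h_{2s}-h_s),\qquad s=r,2r,\dots,\bar R/2.$$
By \eqref{e:pert} and \eqref{e:mass}, $|h_{2s}-h_s|\le Cs^{-1}(s/\bar R)^{2j}$ in $D_s$. So, on the disc $|y|\le\bar R/4$, its Taylor term of degree $k\le j$ is at most $C\bar R^{-1}2^{-k}(s/\bar R)^{j-1}$. By \eqref{e:two}, the term of degree $k\le j$ of $h_r$ is at most $C8^{-2j}$ on the same disc.

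Summing over $s$ and $k$, we find that the Taylor polynomial of degree $j$ of $h_{\bar R}$ is at most $CR^{-1}2^{-j}$ on $|y|\le\bar R/4$. The remainder is at most $2^{-j}$ there, because $|h_{\bar R}|\le1$ in $D_{\bar R}$. We conclude by \eqref{e:hm} and \eqref{e:mass}.
\end{proof}

\subsection{Proof of Proposition \ref{p:uc}}
Let $\Phi(r)=-\log E(0,r)$. This function is nonincreasing. By the hypothesis and \eqref{e:hm}, $\Phi(r)/\log(1/r)\to\infty$ as $r\to0$.

We first fix the constants. Put $b=1024$ and $\alpha=\sigma/20$. Choose an integer $q\ge1$ with $\alpha(1+\frac1{8b})^q>2$, and set
$$
K=2^{q+3},\qquad\eta=\frac1{64K}.
$$
This is legitimate because $\sigma$ does not depend on $\eta$. Note that $(1-\eta)^{8j}\ge e^{-\phi/4}$ whenever $j\le K\phi$.

Assume by contradiction that $\Phi(r)<\infty$ for all $r>0$.

\smallskip
\emph{Step 1. For small $r$,}
\begin{equation}\label{e:A}
\Phi(r/256)\ge\tfrac K2\,\Phi(r).
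\end{equation}
We apply Lemma \ref{l:three} at the origin with $R=r/8$ and $j=\lfloor K\Phi(r)\rfloor$. For $s\le R$ we have $M(8s)\le E(0,8s)^{1/2}e^{-\Phi(r)/2}$, so \eqref{e:thr} holds if $r$ is small. The last hypothesis of the lemma holds as soon as the inner radius is small enough. This proves \eqref{e:A}, since $\log2>1/2$.

\smallskip
\emph{Step 2. Let $L\le r/4$ be small. Suppose that $S(y_0,L)$ is admissible for all $|y_0|\le r$, and that $\Phi(r+bL)\ge\frac{200}\sigma\log\frac1L$. Then}
\begin{equation}\label{e:B}
\Phi(r)\ge\min\big\{\alpha\,\Phi(r-L),\ \tfrac K2\,\Phi(r+bL)\big\}.
\end{equation}
Let $j$ be the integer part of $\min\{\frac\sigma{10}\Phi(r-L),\,K\Phi(r+bL)\}$. This minimum is at least $20\log(1/L)$. For $|y_0|\le r-2L$, Lemma \ref{l:three} applies with radii $L$ and $128L$, since $e^{-10j}\le128^{-2j}$. It gives $E(y_0,4L)\le CL^{-1}2^{-j}$. The interval $(-r,r)$ is covered by at most $1/L$ intervals $(y_0-4L,y_0+4L)$ of this kind. Hence $E(0,r)\le CL^{-2}2^{-j}$, and \eqref{e:B} follows.

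\smallskip
\emph{Step 3. Choice of the scale.}
Fix a small $r_0$ and put $s_k=r_0(1+2^{-k})$. Since $\Phi(r_0)<\infty$, there is a first $i\ge0$ with $\Phi(s_{i+1})\le2\Phi(s_i)$. Thus
\begin{equation}\label{e:borel}
\Phi(s_k)\ge2^k\Phi(2r_0)\qquad\text{for }k\le i .
\end{equation}
Let $s=s_i$. Choose $r_*\in(0,s)$ at which the function $\Phi(r)(s-r)^{-q}$ is at most twice its infimum over $(0,s)$.

Comparing with $r=s_{i+1}$, and using $\Phi(r_*)\ge\Phi(s)$, we get $s-r_*\ge r_02^{-i-3}$. Comparing with $r=s/2$, we get $\Phi(r_*)\le2^{q+1}\Phi(s/2)<\frac K2\Phi(s/2)$. So $r_*>s/512$, by \eqref{e:A}.

Put $L=(s-r_*)/8b$, so that $cr_02^{-i}\le L\le r_*/4$. By the choice of $r_*$, $q$ and $K$,
$$
\alpha\Phi(r_*-L)\ge\tfrac\alpha2\big(1+\tfrac1{8b}\big)^q\Phi(r_*)>\Phi(r_*),
\qquad
\tfrac K2\Phi(r_*+bL)\ge\tfrac K4\big(\tfrac78\big)^q\Phi(r_*)>\Phi(r_*).
$$
This contradicts \eqref{e:B}, provided that the hypotheses of Step 2 hold at $r_*$.

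\smallskip
\emph{Step 4. Verification of the hypotheses.}
Recall that $\Phi(2r_0)/\log(1/r_0)$ is as large as we wish. The lower bound on $\Phi(r_*+bL)\ge\Phi(s_i)$ then follows from \eqref{e:borel} and $L\ge cr_02^{-i}$.

Let $|y_0|\le r_*$ and $L\le\rho\le r_0/8$. Then $r_*+\rho\le s_0$. Let $k\le i$ be the largest index with $r_*+\rho\le s_k$. We have $\rho\ge cr_02^{-k}$: for $k=i$ this is the bound on $L$, and for $k<i$ it follows from $\rho>s_{k+1}-r_*$. By \eqref{e:borel},
$$
M(y_0,\rho)\le\exp\big(-2^k\Phi(2r_0)\big)\le\rho^4 .
$$
So the region $L\le|z_1-y_0|<r_0/8$ contributes at most $Cr_0$ to $\kk(y_0,L)$. In the remaining region $|z_1|\le17|z_1-y_0|$, so its contribution is at most $C\sqrt\delta$ by Lemma \ref{l:sing}. Hence $S(y_0,L)$ is admissible.

\smallskip
We have proved that $E(0,r)=0$ for some $r>0$. Then $\mu$ vanishes in $S(0,r)$, so $u$ is harmonic near the origin. Moreover $h_r\equiv0$ by \eqref{e:hm}. By \eqref{e:normal}, the coincidence set near the origin is the graph of $g_r$. \qed

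\section{Points of finite order}\label{s:order}

\subsection{A three-scale lemma}

\begin{lemma}\label{l:scales}
For every non-integer $\lambda>0$ there are $\theta\in(0,1/4)$ and $e_\lambda>0$ with the following property. Let $S(y_0,\theta^2s)$ be admissible and $e(y_0,s)\le e_\lambda$. Then
$$
\EE(y_0,\theta s)\ge\theta^\lambda\EE(y_0,s)\quad\Longrightarrow\quad\EE(y_0,\theta^2s)\ge\theta^\lambda\EE(y_0,\theta s).
$$
\end{lemma}

\begin{proof}
By \eqref{e:mono} we may assume $\EE(s)>0$. Let $f=h_{s/2}/\EE(s)$, so that $|f|\le C$ in $D_{s/2}$. By \eqref{e:pert} and \eqref{e:cap},
$$
\Big|\frac{\EE(\rho)}{\EE(s)}-\sup_{D_\rho}|f|\Big|\le\frac{C\theta^{-2}}{|\log e_\lambda|}\qquad\text{for }\rho=\theta s,\ \theta^2s .
$$
We choose $e_\lambda$ after $\theta$, so that this error is at most $\theta^{2\lambda+1}$.

Let $\gamma={\rm dist}(\lambda,\mathbb Z)$ and $A=\EE(\theta s)/\EE(s)\ge\theta^\lambda$. The Taylor terms of $f$ of degree greater than $\lambda$ contribute at most $C_\lambda\theta^{\lambda+\gamma}$ on $D_{\theta s}$. So, for $\theta$ small, some term of degree less than $\lambda$ has supremum at least $c_\lambda A$ on $D_{\theta s}$. By Cauchy's estimate, $\sup_{D_{\theta^2s}}|f|\ge c_\lambda\theta^{\lambda-\gamma}A\ge2\theta^\lambda A$, which proves the claim.
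\end{proof}

If $\delta$ is small and $(y_0,t_0)\in\freq^2(u)\cap B_{1/2}$, then
\begin{equation}\label{e:decay}
\EE(y_0,\rho)\le C(\rho/s)^{3/2}\EE(y_0,s)\qquad\text{for all }0<\rho\le s\le1 .
\end{equation}
Indeed, take $\lambda=3/2$. If $\EE(\theta s)>\theta^{3/2}\EE(s)$ for some $s$, then Lemma \ref{l:scales} can be iterated, and this contradicts the bound $\EE(\rho)\le C\rho^2$ of Lemma \ref{l:sing}. The intermediate scales are handled by \eqref{e:mono}.

\subsection{The order of a point}

\begin{prop}\label{p:order}
Let $0\in\freq^2(u)$ have blow-up $P$, and suppose that it is not of type {\rm(ii)}. Then $\EE(s):=\EE(0,s)>0$ for small $s$. There are an integer $l\ge2$ and a sign $\varsigma$ such that, for every fixed $R>0$, as $s\to0$,
\begin{equation}\label{e:tangent}
\frac{M(Rs)}{s\,\EE(s)}\to0,\qquad\frac{h_{Rs}(sy)}{\EE(s)}\to\varsigma\,(2y)^l\quad\text{uniformly for }|y|<R/2 .
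\end{equation}
In particular $\EE(s)=s^{l+o(1)}$.
\end{prop}

\begin{proof}
Fix a non-integer $\lambda>0$. By \eqref{e:origin}, Lemma \ref{l:scales} and \eqref{e:mono}, one of the following holds for all small $\rho\le s$:
$$
({\rm D}_\lambda)\quad\EE(\rho)\le C_\lambda(\rho/s)^\lambda\EE(s),\qquad\qquad({\rm G}_\lambda)\quad\EE(\rho)\ge c_\lambda(\rho/s)^\lambda\EE(s)>0 .
$$
By Proposition \ref{p:uc}, $({\rm G}_\lambda)$ holds for some $\lambda$. Let $l$ be the infimum of these $\lambda$. By \eqref{e:origin}, $l\ge2$.

The values of $\EE$ at comparable scales are comparable. So \eqref{e:cap} and \eqref{e:origin} give the first claim in \eqref{e:tangent}. Let $s_i\to0$. Along a subsequence, $h_{Rs_i}(s_iy)/\EE(s_i)$ converges for each $R$, and by \eqref{e:pert} the limit does not depend on $R$. It is therefore an entire function $H$, real on the real axis, and
$$
\sup_{|y|<\rho/2}|H|=\lim_i\frac{\EE(\rho s_i)}{\EE(s_i)}.
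$$
This quantity equals $1$ at $\rho=1$. It is $O(\rho^\lambda)$ as $\rho\to\infty$ for every $\lambda>l$, and $O(\rho^\lambda)$ as $\rho\to0$ for every $\lambda<l$. Hence $l$ is an integer and $H=\pm(2y)^l$.

Two sequences of scales with bounded ratio give the same sign. So the sign is constant for small $s$.
\end{proof}

\section{Cusps and double points: Proof of Theorem \ref{t:class}}\label{s:class}

In the next two statements, $u_i$ is a sequence of $\delta_i$-close solutions with pressures $\mu_i$, and $S_i=S(y_i,s_i)$ is a sequence of strips. Their excesses $\EE_i>0$ and $e_i$ satisfy
\begin{equation}\label{e:seq}
\kk(y_i,s_i)\to0,\qquad e_i\to0,\qquad\mu_i(S_i)=o(s_i\EE_i).
\end{equation}

\subsection{The pressure per unit length}

\begin{lemma}\label{l:density}
Assume \eqref{e:seq}, and suppose that $h_{S_i}(y_i+s_iy)/\EE_i\to H(y)$ locally uniformly for $|y|<1/2$. Then for every interval $J\Subset(-1/2,1/2)$,
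$$
\frac{|\log e_i|}{s_i\EE_i}\,\mu_i\big((y_i+s_iJ)\times\R\big)\to\int_JH_-\,dy .
$$
\end{lemma}

\begin{proof}
We translate and rescale so that $y_i=0$ and $s_i=1$. Then $\EE_i=e_i$. The left-hand sides define measures on $(-1/2,1/2)$. By Lemma \ref{l:cap} they are locally bounded, and every weak limit $\pi$ satisfies $\pi\le H_-\,dy$.

For the opposite inequality, let $\chi\ge0$ be continuous and compactly supported in $(-1/2,1/2)$, and let $\eps>0$ be small. We evaluate $w_{S_i}+G*(\mu_i|_{S_i})\ge0$ at $(y,g_{S_i}(y)+\tau)$, average over $|\tau|\le\eps\sqrt{e_i}$, and integrate against $\chi$. By \eqref{e:normal},
$$
-\int\chi\,(h_{S_i}+2\eps^2e_i)\,dy\le\int_{S_i}\phi_i\,d\mu_i ,
$$
where $\phi_i(z)$ is the corresponding integral of the kernel.

Since $g_{S_i}'\to0$, for $z_1$ within distance $\eps$ of the support of $\chi$ the part $|y-z_1|<\eps$ of this integral is at most
$$
(1+o(1))\big(2\log\tfrac1{\eps\sqrt{e_i}}+C\big)\sup_{|y-z_1|<\eps}\chi .
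$$
The remaining part is at most $C_{\eps,\chi}$ for every $z$. Since $\mu_i(S_i)=o(e_i)$, we may divide by $e_i$, let $i\to\infty$ and then let $\eps\to0$. We obtain $-\int\chi H\le\int\chi\,d\pi$. As $\pi\ge0$, this gives $\pi\ge H_-\,dy$.
\end{proof}

\subsection{The cross-section where $h$ is negative}

\begin{prop}\label{p:section}
Assume \eqref{e:seq}, and suppose that $\sup_{D(y_i,s_i)}|h_{S_i}/\EE_i+1|\to0$. Then, for large $i$ and for $y$ near $y_i$, the set $\{t:|t|\le1,\ (y,t)\in\Lambda(u_i)\}$ is an interval $[g_-(y),g_+(y)]$. Its endpoints are regular points and depend analytically on $y$. Moreover,
$$
g_\pm'(y_i)\to0,\qquad\big(g_+(y_i)-g_-(y_i)\big)^2=\EE_i\,|\log e_i|^{-1+o(1)} .
$$
\end{prop}

\begin{proof}
All strips in this proof are centered at $y_i$, and we often omit the index $i$.

\smallskip
\emph{Step 1. Descent to the scale of the width.}
Put $\rho_j=2^{-j}s_i$ and
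$$
A_j=-h_{\rho_j}(y_i),\quad X_j=\log\frac{\rho_j^2}{A_j},\quad
\omega_j=\frac{\sup_{D_{\rho_j}}|h_{\rho_j}+A_j|}{A_j},\quad m_j=\frac{M(\rho_j)}{\rho_jA_j}.
$$
As $i\to\infty$ we have $A_0/\EE_i\to1$, $X_0\to\infty$ and $\omega_0,m_0\to0$.

As long as the strips are admissible, $\omega_j$ and $m_j$ are small, and $X_j$ is large, the estimates \eqref{e:pert}, \eqref{e:flow}, \eqref{e:cap} and the Schwarz lemma give
$$
0\le A_j-A_{j+1}\le Cm_jA_j,\qquad\omega_{j+1}\le\tfrac23\omega_j+Cm_j,\qquad m_{j+1}\le C/X_j .
$$
In particular,
\begin{equation}\label{e:slow}
2^{-1/4}A_j\le A_{j+1}\le A_j,\qquad1\le X_j-X_{j+1}\le2\log2 .
\end{equation}
Also $\kk(y_i,\rho_{j+1})\le\kk(y_i,s_i)+C\sum_{k\le j}e^{-X_k}\le o(1)+Ce^{-X_j}$.

Fix a large constant $X_*$. By induction, these estimates continue up to the first index $j_*$ with $X_{j_*}<X_*$. For $j\le j_*$,
\begin{equation}\label{e:flat}
\omega_j+m_j+\kk(y_i,\rho_j)\le o(1)+C/X_j .
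\end{equation}
Let $\rho=\rho_{j_*}$. Then $\rho/s_i\to0$ and $c\rho^2\le A_{j_*}\le C\rho^2$.

\smallskip
\emph{Step 2. The size of $\rho$.}
Take any indices $j=j(i)$ with $2\le j<j_*$ and $X_j\to\infty$. By \eqref{e:flat}, Lemma \ref{l:density} applies to the strips of radius $\rho_{j-2}$, with $H=-1$. So the pressure per unit length is asymptotic to $A_j/X_j$, in the weak sense, for $|z_1-y_i|\le\rho_j$.

On the support of $\mu$, the kernel in \eqref{e:flow} at $y=y_i$ equals $(1+o(1))|z_1-y_i|^{-1}$, by \eqref{e:contact}, \eqref{e:pert} and \eqref{e:flat}. Therefore
$$
A_j-A_{j+1}=(2\log2+o(1))\frac{A_j}{X_j},\qquad X_j-X_{j+1}=2\log2+o(1).
$$
That is, $\log(A_{j+1}/A_j)=(1+o(1))\log(X_{j+1}/X_j)$. By \eqref{e:slow}, the indices with $j<2$ or with bounded $X_j$ contribute a bounded amount to the sum over $j$. Hence $A_{j_*}=A_0X_0^{-1+o(1)}$, and
\begin{equation}\label{e:rho}
\rho^2=\EE_i\,|\log e_i|^{-1+o(1)} .
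\end{equation}

\smallskip
\emph{Step 3. The blow-up at scale $\rho$ is two-dimensional.}
Let $x_i=(y_i,g_\rho(y_i),0)$ and $U_i=\rho^{-2}u_i(x_i+\rho\,\cdot)$. Let $\tilde\mu_i$ be the corresponding rescaling of $\mu_i|_{S_i}$. By Step 1,
\begin{equation}\label{e:growth}
\tilde\mu_i(\{|z_1|<R\})\le CR^{5/4}\qquad\text{for all }R\ge1 .
\end{equation}
By \eqref{e:contact}, the coincidence points of $U_i$ with $|z_1|\le1$ and $|z_2|\le1/(2\rho)$ lie in a fixed ball. We write $U_i=q_i+N_i$, where
$$
N_i(x)=\int\big(G(x-z)-G(z)\,{\bf 1}_{\{|z_1|\ge1\}}\big)\,d\tilde\mu_i(z).
$$
By \eqref{e:growth}, for $R\ge1$,
\begin{equation}\label{e:N}
\frac1{|B_R|}\int_{B_R}\big(|N_i|+R\,|\nabla N_i|\big)\le CR^{1/4}.
\end{equation}

The function $q_i$ is the rescaling of $W_{S_i}$ plus a constant. By Lemma \ref{l:strip}(a), $D^2q_i\to D^2P$ locally uniformly. Also $q_i(0)=-A_{j_*}/\rho^2\in[-C,-c]$. Summing \eqref{e:pert} over dyadic scales gives $|g_\rho(y_i)-g_{s_i}(y_i)|\le C\rho$. Hence $\de_tq_i(0)$ is bounded, and
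$$
|\de_yq_i(0)|\le\frac{|h_{s_i}'(y_i)|}\rho+C\kk(y_i,s_i)\le C\Big(\frac\rho{s_i}\Big)^{3/4}+o(1)\to0 ,
$$
where we used $A_0\le(s_i/\rho)^{1/4}A_{j_*}$.

Along a subsequence, $q_i\to q=P+\beta t+\gamma$ with $\gamma<0$. By \eqref{e:N} and (P1), $U_i$ converges locally in $C^1$, up to the plane, to an entire solution $U$. The subharmonic function $|\de_yU|$ has mean at most $CR^{-3/4}$ on $B_R$, so it vanishes. The pressure of $U$ is not zero. Otherwise $N_i\to0$ by \eqref{e:growth}, and $U(0)=\gamma<0$, which is impossible.

\smallskip
\emph{Step 4. Conclusion.}
Let $\zeta=t+ix_3$. The function $f=(\de_tU-i\de_3U)^2$ is holomorphic for $x_3>0$. It is real on the real axis, because $\de_tU\,\de_3U=0$ there, so it extends to an entire function. By \eqref{e:N} it is a quadratic polynomial with leading coefficient $4$. On the real axis it is negative exactly where the pressure is positive. Hence
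$$f=4(\zeta-a_-)(\zeta-a_+),\qquad a_-<a_+.$$
So $\Lambda(U)=\{a_-\le t\le a_+\}$, and both edges consist of regular points.

By uniform convergence, the coincidence points of $U_i$ with $|y|\le1$ approach this set. By convergence of the pressures, $\Lambda(U_i)$ contains any given compact subset of its interior when $i$ is large.

In a small ball around $(0,a_+,0)$ we have $\de_tU\ge0$, with strict inequality off the plane. Fix $\eps>0$. By (P4), $\eps\,\de_tU_i\pm\de_yU_i\ge0$ in the ball of half the radius, for large $i$. So there $\Lambda(U_i)$ is the subgraph of an $\eps$-Lipschitz function. By (P2), the graph consists of regular points and is analytic. The same argument applies at $a_-$.

Thus the cross-section of $\Lambda(u_i)$ is an interval of length $(a_+-a_-+o(1))\rho$. Since every subsequence has a further subsequence with these properties, the proposition follows from \eqref{e:rho}.
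\end{proof}

\subsection{Proof of Theorem \ref{t:class}}
We may assume that the blow-up is $P$ and that we are not in case (ii). Let $l$ and $\varsigma$ be given by Proposition \ref{p:order}. Near the origin, $\Lambda(u)$ lies in the cone $|t|\le|y|$.

\smallskip
\emph{Step 1. The shape of the coincidence set.}
Let $y\ne0$ be small and real. If $\varsigma y^l>0$, then $h_{4|y|}(y)>0$ by \eqref{e:tangent}. By \eqref{e:contact} there is no coincidence point over $y$.

Now let $y_i\to0$ with $\varsigma y_i^l<0$. Put $a(s)=[h_s]_l$, the coefficient being taken at the origin. By \eqref{e:tangent},
$$a(s)s^l=(\varsigma2^l+o(1))\EE(s).$$
We rescale $u$ by $4|y_i|$ and consider the strips that correspond to $S(y_i,\theta_i|y_i|)$. If $\theta_i\to0$ slowly enough, then by \eqref{e:tangent}, \eqref{e:pert} and \eqref{e:origin} they satisfy the hypotheses of Proposition \ref{p:section}. In the original variables,
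$$
\EE_i=(1+o(1))\,|a(|y_i|)|\,|y_i|^l,\qquad|\log e_i|=(1+o(1))X(|y_i|),
$$
where $X(s)=\log\big(s^{2-l}/|a(s)|\big)$.

So we are in case (i) if $l$ is even and $\varsigma=1$. We are in case (iv) if $l$ is even and $\varsigma=-1$. If $l$ is odd, we are in case (iii), possibly after a rotation by $\pi$. In the last two cases $g_\pm'(y)\to0$ as $y\to0$, and
\begin{equation}\label{e:w2}
(g_+(y)-g_-(y))^2=|a(|y|)|\,|y|^l\,X(|y|)^{-1+o(1)} .
\end{equation}

\smallskip
\emph{Step 2. The behavior of $a(s)$.}
We apply Lemma \ref{l:density} to the rescalings of $S(0,4s)$. For $s/2\le|z_1|<s$, the pressure per unit length is asymptotic to $(a(s)z_1^l)_-/X(s)$ in the weak sense. By \eqref{e:origin} and \eqref{e:contact}, on this part of the support of $\mu$ the coefficient of $y^l$ in the kernel of \eqref{e:flow} is $(1+o(1))\,{\rm sgn}(z_1)^l|z_1|^{-l-1}$.

The number of sides of the origin on which $\varsigma z_1^l<0$ is $\nu$. Therefore
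$$
a(s/2)-a(s)=-(\nu+o(1))\log2\;\frac{a(s)}{X(s)} .
$$
Put $T=\log(1/s)$ and $B=\log(1/|a(s)|)$, so that $X=(l-2)T+B\to\infty$. When $T$ increases by $\log2$, the quantity $B$ increases by $(\nu+o(1))\log2/X$.

If $l\ge3$, this gives first $B=o(T)$, and then $B=(\frac\nu{l-2}+o(1))\log T$. If $l=2$, then $\nu=2$ and $B^2=(4+o(1))T$. Substituting in \eqref{e:w2}, we obtain \eqref{e:width}. \qed

\section{Existence of points of every order: Proof of Theorem \ref{t:exist}}\label{s:exist}

We use a topological shooting argument of Wa\.zewski type. Fix $l\ge2$ and a small $\eps>0$. In this section the constants may depend on $l$, and we put $\omega=C_1/|\log\eps|$, with $C_1$ large.

\smallskip
\emph{Step 1. A family of solutions.}
For $\xi\in\R^l$ with $|\xi|\le2$, let
$$
H_\xi=P-\eps\,{\rm Re}\Big(\zeta^l+\sum_{j<l}\xi_j\zeta^j\Big),\qquad\zeta=y+ix_3 .
$$
Let $\phi_\xi$ minimize $\int_{\R^3}|\nabla\phi|^2$ among the functions in $\dot H^1(\R^3)$ with $\phi\ge-H_\xi$ on the closed disc of radius $100$ in the plane. Then $u_\xi=H_\xi+\phi_\xi$ is a solution in $B_{100}$. It is even in $t$ and depends continuously on $\xi$.

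We have $0\le\phi_\xi\le C\eps$, and $\phi_\xi$ is the potential of a measure supported in $\{|t|\le C\sqrt\eps\}$. By the proof of Lemma \ref{l:cap}, this measure has mass at most $C\eps/|\log\eps|$. So $u_\xi$ is $C\eps$-close. By symmetry, $g_s\equiv0$ for the admissible strips centered at $0$.

\smallskip
\emph{Step 2. The iteration.}
Let $s_m=2^{-m}$, and write
$$
h_{s_m}(s_my)=-A_m\Big(y^l+\sum_{j<l}b_{m,j}y^j+y^{l+1}r_m(y)\Big).
$$
Consider the conditions
\begin{equation}\label{e:good}
\begin{gathered}
0<A_m\le2\eps s_m^2,\qquad\sup_{|y|<1/2}|r_m|\le1,\\
M(s_m)\le\omega s_mA_m,\qquad\kk(0,s_m)\le C\eps .
\end{gathered}
\end{equation}
They hold for $m=0$, and $b_0=\xi+O(\omega)$.

Suppose that \eqref{e:good} holds and that $|b_k|\le1$ for all indices $k\le m$. Then the next strip is admissible, and \eqref{e:pert} gives
$$
A_{m+1}=2^{-l}(1+O(\omega))A_m,\qquad r_{m+1}(y)=\tfrac12r_m(y/2)+O(\omega),\qquad b_{m+1}=Lb_m+O(\omega).
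$$
Here $L$ is the diagonal matrix with entries $2^{l-j}\ge2$. The bound on $M(s_{m+1})$ follows from \eqref{e:cap}.

If $l\ge3$, the quotients $A_m/s_m^2$ decay geometrically, and the bound on $\kk$ follows. If $l=2$, then \eqref{e:flow} gives
$$
\frac{A_m}{s_m^2}-\frac{A_{m+1}}{s_{m+1}^2}=\int_{s_{m+1}\le|z_1|<s_m}\frac{2z_1^2-z_2^2}{2|z|^5}\,d\mu\ge c\,\big(\kk(0,s_{m+1})-\kk(0,s_m)\big).
$$
We used that $|z_2|\le C\sqrt\eps\,s_m$ on this part of the support, by \eqref{e:contact} at the previous scale (by Step 1, if $m=0$). Summing over the indices, we bound $\kk$ again. So in both cases \eqref{e:good} holds for $m+1$.

\smallskip
\emph{Step 3. Choice of the parameter.}
Let $O_0=\{\xi:|b_0|<1\}$ and $O_{m+1}=\{\xi\in O_m:|b_{m+1}|<1\}$. These sets are open and bounded. We have $\overline O_{m+1}\subset O_m$, and $|b_m|=1$ on $\de O_m$. By homotopy and excision for the Brouwer degree,
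$$
\deg(b_{m+1},O_{m+1},0)=\deg(Lb_m,O_m,0)=\deg(b_m,O_m,0)=\dots=1 .
$$
Hence there is $\xi\in\bigcap_mO_m$.

For this $\xi$, the estimates \eqref{e:good} and Lemma \ref{l:strip} give $|u_\xi(x)|\le C|x|^2$. Letting $m\to\infty$ in \eqref{e:normal} gives $u_\xi(0,t,0)\ge t^2/2$. So the origin is a free boundary point of frequency $2$.

By symmetry, the trace of its blow-up is $\beta_1t^2+\beta_2y^2$, with $\beta_2=\lim[h_{s_m}]_2$. This limit is zero if $l\ge3$, and it is nonpositive if $l=2$. Since the trace is nonnegative, $\beta_2=0$, and the blow-up is a multiple of $P$.

Finally, $\EE(s_m)$ is comparable to $A_m$. So the integer in Proposition \ref{p:order} is $l$, and $\varsigma=-1$. By Section \ref{s:class}, the origin is a cusp or a double point of order $l$. \qed

\section{Superharmonic obstacles: Proofs of Theorems \ref{t:finite} and \ref{t:loads}}\label{s:global}

Under (A) or (B), the set $\Lambda(u)$ is a compact subset of $\{\varphi>0\}$. By \cite[Theorem 1.1 and Section 3]{BFR}, at every $x_0\in\Gamma(u)$ the supremum of $u-\varphi$ over the disc of radius $r$ around $x_0$ is at least $cr^2$, for small $r$. So, after the reduction to zero obstacle, every free boundary point has frequency $3/2$ or $2$.

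\subsection{Proof of Theorem \ref{t:finite}}
Let $F$ be the set of points of type (i), (iii) or (iv). By (P2) and Theorem \ref{t:class}, every point of $\Gamma(u)$ has a neighborhood that contains at most one point of $F$. Since $\Gamma(u)$ is compact, $F$ is finite.

The set $\Gamma(u)\setminus F$ is an analytic one-dimensional manifold. Near a point of $F$ it consists of zero, two or four arcs ending at that point. The remaining part is compact, so it is covered by finitely many arcs. Hence $\Gamma(u)\setminus F$ has finitely many components, and each is a Jordan curve or an arc with endpoints in $F$.

Thus $\Gamma(u)$ is a finite planar graph, and its complement has finitely many components. Each of these lies either in $\Lambda(u)$ or outside it, which proves the last claim. \qed

\subsection{Proof of Theorem \ref{t:loads}}
Suppose that $\tau_i\to\tau_0>-\max\varphi$, with $\tau_i\ne\tau_0$, and that $u_{\tau_i}$ has a singular point $x_i=(y_i,t_i)$. We may assume $x_i\to0$. Let $U_i$ and $U$ be the local reductions of $u_{\tau_i}$ and $u_{\tau_0}$ to zero obstacle, with pressures $\mu_i$ and $\mu$.

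\smallskip
\emph{Step 1. Monotonicity.}
For $\tau<\tau'$ the comparison principle gives $0\le u_{\tau'}-u_\tau\le\tau'-\tau$. The second inequality is strict off the plane, and it is an equality on the coincidence set of $u_\tau$. So the pressure increases with $\tau$. It follows that $U_i\to U$, and that $\psi_i=|U_i-U|$ is positive and harmonic off the plane, with $\Delta\psi_i=4\pi|\mu_i-\mu|$.

In the upper half-space, $f=-\de_3u_{\tau_0}$ is positive and harmonic. At interior points of the coincidence set, $\de_3f=\Delta\varphi\le0$, so $f>0$ there by Hopf's lemma. The pressure of $U_i$ vanishes at $x_i$, hence that of $U$ vanishes at $0$. So $0\in\Gamma(U)$, and by (P2), $0\in\freq^2(U)$.

Suppose that the blow-up at $0$ is positive on the punctured plane. By (P3), in a fixed ball $\Lambda(U)=\{0\}$ and $\Lambda(U_i)=\{x_i\}$ for large $i$. Then $\psi_i$ is harmonic, hence positive, in that ball. But it vanishes at $0$ or at $x_i$, a contradiction.

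So we may assume that the blow-up is $P$. After rescaling, $U$ and $U_i$ are $\delta$-close with $\delta$ small. We mark with $i$ the quantities attached to $U_i$.

\smallskip
\emph{Step 2. Choice of the scale.}
Put $c_i(s)=\psi_i(0,0,s)$ and $\EE(s)=\EE(0,s)$. Since $\psi_i$ is positive and harmonic in a half-ball, for each fixed $R\ge1$ and small $s$ we have $c_i(s)\ge c\,s\,c_i(1)$ and
\begin{equation}\label{e:harnack}
\frac1{|B_{Rs}|}\int_{B_{Rs}}\psi_i+\frac{|\mu_i-\mu|(B_{Rs})}s\le C_R\,c_i(s).
\end{equation}

If $0$ is of type (ii), then $\EE(s)=0$ for small $s$. We choose $s_i\to0$ so slowly that $|x_i|\le s_i$ and $c_i(s_i)=o(s_i^2)$.

Otherwise, fix a small $s_0$. Let $s_i$ be the largest dyadic number $s\le s_0$ such that $s\le|x_i|$ or $c_i(s)\ge\EE(s)$. It exists because $\EE(s)=o(s^2)$, and $s_i\to0$. By maximality, Harnack's inequality and Proposition \ref{p:order}, we have $|x_i|\le2s_i$ and $c_i(s_i)\le C\EE(s_i)$.

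In both cases, $\mathcal N_i:=\EE(s_i)+c_i(s_i)$ is positive and is $o(s_i^2)$. In particular $s_i^{-2}U_i(s_i\,\cdot)\to P$. Along a subsequence, $x_i/s_i\to(y_\infty,0)$ and $c_i(s_i)/\mathcal N_i\to\gamma$.

\smallskip
\emph{Step 3. The limit.}
Fix a large $R$ and let $S=S(0,Rs_i)$. By Lemma \ref{l:sing}, this strip is admissible for both solutions, and their pressures in $S$ are carried by $B_{4Rs_i}$. Up to a sign, $W^i_S-W_S$ equals
$$
\Psi_i=\psi_i+G*\big(|\mu_i-\mu|\big|_S\big).
$$
This function is positive and harmonic in $B_{Rs_i}$. By \eqref{e:harnack}, it extends to the complex ball of radius $Rs_i/2$ with the bound $C_R\,c_i(s_i)$.

We interpolate linearly between $w_S$ and $w_S^i$, as in the proof of Lemma \ref{l:strip}(c). For $|y|\le Rs_i/4$, this shows that $h^i_S(y)-h_S(y)$ is, up to the same sign, an average of values $\Psi_i(y,t,0)$ with $|t|\le Rs_i/8$. As $R$ is arbitrary, $\EE^i(0,Rs_i)\le C_R\,\mathcal N_i$ for every large $R$. By \eqref{e:cap}, both pressures of $S$ are therefore $o(s_i\mathcal N_i)$.

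Consequently $\psi_i(s_i\,\cdot)/\mathcal N_i$ converges in $L^1_{loc}$, along a subsequence, to a nonnegative harmonic function on $\R^3$. This is the constant $\gamma$. The functions $\Psi_i(s_i\,\cdot)/\mathcal N_i$ have the same limit. Using \eqref{e:tangent} when $0$ is not of type (ii), we obtain
$$
\frac{h^i_S(s_iy)}{\mathcal N_i}\to H(y)=\beta y^l\pm\gamma\qquad\text{for }|y|\le R/4 .
$$
In case (ii), $\beta=0$ and $\gamma=1$. Otherwise $\beta\ne0$, $l\ge2$, and by the choice of $s_i$ either $\gamma\ne0$ or $y_\infty\ne0$.

On the other hand, by \eqref{e:pert}, for each fixed $\rho\le1$,
$$
\frac{\EE^i(y_i,\rho s_i)}{\mathcal N_i}\to\sup_{|y-y_\infty|<\rho/2}|H| .
$$
Since $x_i\in\freq^2(U_i)$, the estimate \eqref{e:decay} shows that this limit is at most $C\rho^{3/2}$. Thus $H(y_\infty)=H'(y_\infty)=0$.

In case (ii) this is impossible. In the other case, $H'(y_\infty)=0$ forces $y_\infty=0$, and then $H(0)=0$ forces $\gamma=0$. This contradiction proves the theorem. \qed

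\end{document}
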